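\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\def\E{{\mathbb E}}
\def\prob{{\mathbb P}}
\def\reals{{\mathbb R}}
\def\normal{{\sf N}}
\def\hx{\widehat{x}}
\def\hv{\widehat{v}}
\def\tw{\tilde{w}}
\def\bg{{\mathbf g}}
\def\cB{{\cal B}}
\def\cost{{\cal C}}
\def\eps{\varepsilon}
\def\de{{\rm d}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{The LASSO risk for incoherent matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
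\maketitle

\begin{abstract}
A vector $x_0\in\reals^N$ is estimated by the LASSO from observations $y=Ax_0+w\in\reals^n$. Bayati and Montanari determined the limit of the normalized risk when $A$ has independent gaussian entries.

We determine this limit for a class of \emph{deterministic} matrices, when the signal has independent symmetric entries and the noise is gaussian. The class contains equiangular tight frames, unions of incoherent bases, and typical subsampled cosine and Hadamard transforms. The result holds for every value of the regularization parameter, with no added ridge term and no restriction on sparsity. The same method proves that, for all incoherent tight frames, noiseless $\ell_1$ minimization has its phase transition exactly at the Donoho--Tanner threshold.
\end{abstract}

\section{Introduction}

Suppose that a signal $x_0\in\reals^N$ is observed through a known matrix $A\in\reals^{n\times N}$ and additive noise,
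\begin{equation}
y=Ax_0+w\,.
\end{equation}
Given $\lambda>0$, a LASSO estimate $\hx$ is any minimizer of
\begin{equation}
\cost(x)=\frac12\|y-Ax\|^2+\lambda\|x\|_1\,.
\end{equation}
Bayati and Montanari \cite{BM12} showed that, for $A$ with independent gaussian entries and $n$ proportional to $N$, the entries of $\hx$ are asymptotically distributed as soft thresholded gaussian observations of the entries of $x_0$. This gives the exact limit of $N^{-1}\|\hx-x_0\|^2$.

The matrices used in signal processing are of another kind: parts of fast transforms, or explicit frames, with little or no randomness. Exact asymptotics for such matrices are available when the cost is strongly convex \cite{DSL24}, which the LASSO cost is not when $n<N$. In the gaussian case one compensates by showing that sets of columns of size proportional to $N$ are uniformly well conditioned. For structured matrices this can be false. The concatenation of the identity and a Walsh--Hadamard matrix, for instance, has null vectors with $O(\sqrt N)$ non-zero entries. Adding such a vector to $\hx$ can change the normalized risk by any constant, and the cost by only $o(N)$.

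The purpose of this paper is to obtain the LASSO risk in spite of this. As in \cite{BM12}, we construct an approximate minimizer by approximate message passing (AMP). The rest of the argument has three parts. First, we prove state evolution for deterministic matrices over a growing number of iterations. Second, we compare the result with the \emph{exact} minimizer, one coordinate at a time, through a translation property of the LASSO. Third, we show that the exact minimizer cannot follow the sparse null vectors, because there are too few of them.

\subsection{Definitions}

We write $\eta(x;\theta)=\sign(x)(|x|-\theta)_+$ for soft thresholding and $\cl(x;\theta)=x-\eta(x;\theta)$ for clipping to $[-\theta,\theta]$. Scalar functions act on vectors entrywise. For a matrix $X$, we denote by $X^*$ its transpose, by $\|X\|$ its operator norm, and by $\|X\|_{\max}$ its largest entry in absolute value. Throughout,
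\[
M\equiv A^*A\,.
\]

\begin{definition}\label{def:inc}
A sequence of deterministic matrices $A(N)\in\reals^{n(N)\times N}$ is \emph{incoherent, with limit spectrum $\nu$}, if there are constants $C_0,c_0>0$ and probability measures $\nu_N$ on $[0,C_0]$, converging weakly to $\nu$, such that:
\begin{itemize}
\item[$(a)$] For $N$ large, $\|M\|\le C_0$ and $\|M-I\|_{\max}\le N^{-1/2}\log^{C_0}N$.
\item[$(b)$] For each compact $J\subset(0,\infty)$ and $N$ large, we have, for all $\gamma\in J$ and $k\in\{1,2\}$,
\[
\Big\|(M+\gamma I)^{-k}-I\int(s+\gamma)^{-k}\,\nu_N(\de s)\Big\|_{\max}\le N^{-c_0}\,.
\]
\end{itemize}
\end{definition}
Taking traces shows that $\nu$ is the limiting eigenvalue distribution of $M$, and that it has mean $1$. We call $A$ a \emph{tight frame} if $AA^*=(N/n)I$. For tight frames with $n/N\to\delta>0$, condition $(b)$ follows from $(a)$, see Section \ref{sec:ex}.

For unbounded signals only, we will also use a weak restricted isometry condition:
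\begin{equation}\label{eq:R}
\|Ar\|\ge\tfrac12\|r\|\quad\text{for all $r$ with at most $N/\log^{C_0}N$ non-zero entries.}\tag{R}
\end{equation}

\subsection{Main result}

\subsubsection{Calibration}

Fix $\lambda,\sigma>0$ and a real random variable $X_0$. Let $Z\sim\normal(0,1)$ be independent of $X_0$, and let $\Lambda\sim\nu$. For $\gamma>0$ set
\begin{equation}\label{eq:param}
Q=\frac{\Lambda}{\Lambda+\gamma}\,,\qquad p=\E Q\,,\qquad \theta=\frac{\lambda(1-p)}{\gamma p}\,.
\end{equation}
The limit is described by two equations for $(\gamma,\tau)\in(0,\infty)^2$:
\begin{align}
p&=\prob\{|X_0+\tau Z|>\theta\}\,,\label{eq:fp1}\\
\tau^2\,\E Q^2&=\frac{\Var(Q)}{(1-p)^2}\,\E\{\cl(X_0+\tau Z;\theta)^2\}+\sigma^2\,\E\frac{\Lambda}{(\Lambda+\gamma)^2}\,.\label{eq:fp2}
\end{align}
They are a form of the replica prediction for orthogonally invariant matrices \cite{VKC16,GAK20}.

\begin{proposition}\label{prop:fp}
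Let $\nu$ be a probability measure on $[0,C_0]$ with mean at least $1/2$.
\begin{itemize}
\item[$(i)$] Equations \eqref{eq:fp1}, \eqref{eq:fp2} have a solution. All solutions lie in a compact subset of $(0,\infty)^2$ that depends only on $C_0$, $\lambda$, $\sigma$ and the law of $X_0$.
\item[$(ii)$] If $\nu$ has mean $1$, and $X_0$ is symmetric with finite variance, the solution is unique.
\end{itemize}
\end{proposition}
The proof is in Appendix \ref{app:fp}. We denote the solution by $(\gamma_*,\tau_*)$, and the corresponding threshold by $\theta_*$.

\subsubsection{Main results}

A function $\psi:\reals^2\to\reals$ is \emph{pseudo-Lipschitz} if $|\psi(a)-\psi(b)|\le L(1+\|a\|+\|b\|)\|a-b\|$ for some $L$.

\begin{theorem}\label{thm:risk}
Let $\{A(N)\}$ be incoherent with limit spectrum $\nu$, and let $\lambda,\sigma>0$. Let the entries of $x_0$ be independent copies of a symmetric random variable $X_0$, and let $w\sim\normal(0,\sigma^2I)$ be independent of $x_0$. Assume either that $X_0$ is bounded, or that $\E X_0^2<\infty$ and \eqref{eq:R} holds for $N$ large.

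Then, for any measurable choice of the minimizer $\hx$ and any pseudo-Lipschitz $\psi$, we have in probability
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\frac1N\sum_{i=1}^N\psi(\hx_i,x_{0,i})=\E\big\{\psi\big(\eta(X_0+\tau_*Z;\theta_*),X_0\big)\big\}\,.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:risk}
Under the same hypotheses, $N^{-1}\|\hx-x_0\|^2\to\E\{[\eta(X_0+\tau_*Z;\theta_*)-X_0]^2\}$ in probability.
\end{corollary}

Symmetry can be dropped from the corollary if the columns of $A$ are multiplied by independent random signs, since these can be moved to the signal. For gaussian matrices, \eqref{eq:main} is the formula of \cite{BM12}. That paper obtains almost sure convergence for deterministic $x_0$ and $w$, which we do not claim. Here the randomness is moved from the matrix to the signal and the noise.

Our second result concerns noiseless measurements. For $\eps\in(0,1)$, the Donoho--Tanner threshold of gaussian matrices \cite{Don06,DMM09} is
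\begin{equation}\label{eq:dc}
\delta_c(\eps)=\min_{a\ge0}\big\{\eps(1+a^2)+(1-\eps)\,\E\,\eta(Z;a)^2\big\}\,.
\end{equation}

\begin{theorem}\label{thm:DT}
Let $\{A(N)\}$ be tight frames with $n/N\to\delta\in(0,1)$ and $\|M-I\|_{\max}\le N^{-1/2}\log^{C_0}N$. Let $s\in\{0,\pm1\}^N$ have independent entries, with $\prob\{s_i=1\}=\prob\{s_i=-1\}=\eps/2$. The following hold with probability tending to one.
\begin{itemize}
\item[$(i)$] If $\delta>\delta_c(\eps)$, every $x_0$ with $\sign(x_0)=s$ is the unique minimizer of $\|x\|_1$ subject to $Ax=Ax_0$.
\item[$(ii)$] If $\delta<\delta_c(\eps)$, no such $x_0$ is a minimizer.
\end{itemize}
\end{theorem}

\subsection{Related work}

The theorem of \cite{BM12} has been made non-asymptotic \cite{MM21}, and extended to correlated gaussian rows \cite{CMW23} and to independent non-gaussian entries \cite{HS23}. For orthogonally invariant matrices, the replica formula was studied rigorously by Gerbelot, Abbara and Krzakala \cite{GAK20}, whose convergence proof needs a sufficiently large ridge term. Tan, Yang and Rush \cite{TYR26} allow any fixed positive ridge term.

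Two papers are closest to Theorem \ref{thm:risk}. Dudeja, Sen and Lu \cite{DSL24} prove that randomly signed deterministic matrices behave as orthogonally invariant ones, provided the penalty is strongly convex or $M$ is bounded below. Definition \ref{def:inc} is modeled on their class. They require entrywise accuracy $N^{-1/2+o(1)}$ for all powers of $M$, so we ask slightly more of $M$ itself and less of other functions of $M$. Li and Sur \cite{LS23} characterize the risk of strongly convex penalties, for invariant matrices and for that class, and treat the LASSO under additional sparsity conditions. Theorem \ref{thm:risk} needs neither strong convexity nor sparsity.

The threshold \eqref{eq:dc} is known to be universal among matrices with independent entries \cite{BLM15,OT18}. It was observed numerically for partial Fourier and Hadamard matrices by Donoho and Tanner \cite{DT09}, and for deterministic frames by Monajemi et al.\ \cite{MJG13}. For incoherent frames with $n$ proportional to $N$, Tropp \cite{Tro08} guarantees recovery of random signals with order $N/\log N$ non-zero entries. For randomly subsampled bounded unitary matrices, Chen et al.\ \cite{CZJ26} recently reached $cN$ entries, with a small constant $c$ and arbitrary signs. To our knowledge, Theorem \ref{thm:DT} is the first to locate the transition for either family.

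The iteration we use is orthogonal, or vector, AMP \cite{MP17,RSF19}, started at its stationary variance as in \cite{DM16,LS23}. For a fixed number of steps, state evolution for structured matrices was obtained by moment methods in \cite{DLS23,WZF24,DSL24,GJKP26}. We use instead Stein kernels, as developed in \cite{Cha09,NP12}. Lemma \ref{lem:words} is related to the asymptotic freeness results of \cite{AF14}, but allows dependent diagonal matrices. Lemma \ref{lem:entropy} rests on Maurey's empirical method, applied to restricted isometries in \cite{RV08}. Concentration of odd Lipschitz functions of a gaussian vector, along a slowly growing number of iterations, is also used in \cite{CZJ26}.

\section{Illustrations}\label{sec:ex}

The theorems apply to a random matrix, independent of the signal and the noise, whenever their hypotheses hold with probability tending to one (condition on the matrix along subsequences). Let $\delta_N=n/N\to\delta>0$.

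\begin{itemize}
\item \emph{Tight frames.} Let $\nu_N$ put mass $\delta_N$ at $1/\delta_N$ and the rest at $0$. Every function of $M$ is affine in $M$, so $(a)$ implies $(b)$. Condition $(a)$ holds for real equiangular tight frames, and for unions of a fixed number of orthonormal bases with mutual scalar products $O(n^{-1/2})$, such as spikes and sines. With $p$ given by \eqref{eq:fp1}, the calibration becomes
\[
\lambda=\theta\,\frac{\delta-p}{\delta(1-p)}\,,\qquad
\tau^2=\delta\sigma^2+\frac{1-\delta}{(1-p)^2}\,\E\{\cl(X_0+\tau Z;\theta)^2\}\,.
\]
\item \emph{Subsampled transforms.} Take $n$ random distinct rows of an orthogonal matrix with entries $O(N^{-1/2})$, multiplied by $\sqrt{N/n}$. This is a tight frame. Condition $(a)$ follows from Hoeffding's inequality. Condition \eqref{eq:R} holds because the restricted isometry property holds up to order $n/\log^4N$ \cite{RV08}. Thus both theorems apply to cosine, Hadamard and real Fourier transforms, and $X_0$ need not be bounded.
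\item \emph{Invariant matrices.} Let $M=O^*\diag(\Lambda_i)O$ with $O$ Haar distributed. Assume the $\Lambda_i$ are bounded, with converging empirical law $\nu_N$ of mean $1+O(N^{-1/2}\log N)$. For a unit vector $u$ and bounded $\varphi$, concentration on the sphere gives
\[
\prob\Big\{\Big|u^*\varphi(M)u-\int\varphi\,\de\nu_N\Big|>t\Big\}\le2e^{-cNt^2}\,.
\]
Polarization and union bounds over nets yield $(a)$, $(b)$ and \eqref{eq:R}. If the $\Lambda_i$ are sampled independently from a law $\nu$ of mean $1$, then $(b)$ also holds with $\nu_N=\nu$.
\item \emph{Gaussian matrices.} Entries $\normal(0,1/n)$ give a special case of the last example. The Marchenko--Pastur equation reads $\gamma=(\delta-p)(1-p)/(\delta p)$. Using $\E\{Q(1-Q)\}=-\gamma\,\de p/\de\gamma$, our equations reduce to those of \cite{BM12}:
\[
\lambda=\theta(1-p/\delta)\,,\qquad \tau^2=\sigma^2+\delta^{-1}\E\{[\eta(X_0+\tau Z;\theta)-X_0]^2\}\,.
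\]
\end{itemize}

\section{Two structural properties and proof of the main results}

\subsection{Some notations}

We write $\<u,v\>=u^*v$, without normalization. The letters $c,C$ denote positive constants independent of $N$, and $N$ is always assumed large. A \emph{dyadic} number is an element of $\{1,2,4,\dots\}$. A random vector $X$ is \emph{subgaussian} if $\E e^{\<a,X\>}\le e^{L^2\|a\|^2/2}$ for all $a$, with $L$ independent of $N$. An odd $L$-Lipschitz function of a standard gaussian vector has this property. The gaussian facts we use are collected in Appendix \ref{app:ref}.

A sequence of numbers or random variables $Y_N\ge0$ is \emph{negligible} if
\[
\E\min(Y_N,1)=O(\log^{-b}N)\quad\text{for every } b\,.
\]
By Markov's inequality, this property is preserved by sums, by fixed positive powers, and by multiplication with a non-negative random variable whose mean is at most a power of $\log N$. Events of probability $O(1/N)$ do not affect it.

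A vector $\hx$ minimizes $\cost$ if and only if
\[
\hv\equiv\lambda^{-1}A^*(y-A\hx)\in\partial\|\hx\|_1\,.
\]
In that case $\<A\hx,z\>\le\lambda\|\hx\|_1=\<A\hx,y-A\hx\>$ whenever $\|A^*z\|_\infty\le\lambda$. So $y-A\hx$ is the projection of $y$ onto the set of such $z$. Hence $\hv=\hv(y)$ does not depend on the minimizer, and is an odd $C$-Lipschitz function of $y$. We say that $r$ is \emph{aligned} with $\hv$ if $\hv_ir_i=|r_i|$ for all $i$.

\subsection{Two structural properties}

The first property allows us to bound $\hx_i$ by looking at the subgradient, which is a stable quantity.

\begin{lemma}\label{lem:shift}
If $\hx_i>0$, then $\hv_i(y+tAe_i)=1$ for every $t\ge-\hx_i$. If $\hx_i<0$, then $\hv_i(y+tAe_i)=-1$ for every $t\le-\hx_i$. Here $e_i$ is the $i$-th basis vector.
\end{lemma}
\begin{proof}
For the data $y+tAe_i$, the vector $\hx+te_i$ has residual $y-A\hx$. Moreover $\hv(y)\in\partial\|\hx+te_i\|_1$. It is therefore a minimizer, with the same subgradient.
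\end{proof}

The second property says that the large entries of null vectors are almost uncorrelated with any subgaussian vector. Let $n_K(u)=|\{i:|u_i|>K/2\}|$, and let
\[
\varphi_0(t)=\sign(t)\min\{(|t|-1)_+,1\}\,.
\]

\begin{lemma}\label{lem:entropy}
Assume $\|M-I\|_{\max}\le\mu\equiv N^{-1/2}\log^{C_0}N$. Let $X\in\reals^N$ be subgaussian and $\varphi\in\{\varphi_0,|\varphi_0|\}$. For each $b\ge1$ there is $b'\ge1$ such that the following holds with probability at least $1-1/N$. For all dyadic $K$ and all $u=(I-M)r$ with $\|r\|_1\le N$,
\begin{equation}\label{eq:ent}
|\<X,\varphi(u/K)\>|\le n_K(u)\log^{-b}N+NK^{-2}\log^{b'}N\,.
\end{equation}
In particular, for all dyadic $K$ and all $r\in\ker A$ with $\|r\|_1\le N$,
\begin{equation}\label{eq:ent2}
\max\big\{|\<X,\eta(r;K)\>|,\ |\<X,|\eta(r;K)|\>|\big\}\le4N\log^{-b}N+2NK^{-1}\log^{b'}N\,.
\end{equation}
\end{lemma}
\begin{proof}
Since $\|u\|_\infty\le\mu N$, we may assume $K\le\mu N$. Put $\beta=\log^{-b-2}N$ and $m=\lceil8(\mu N/(\beta K))^2\log N\rceil$. The vector $u$ is a convex combination of $0$ and the $2N$ vectors $\pm N(I-M)e_j$, whose entries are at most $\mu N$ in absolute value. Sample $m$ of these independently, with the weights of the combination. By Hoeffding's inequality, their average $\tilde u$ satisfies $\|u-\tilde u\|_\infty\le\beta K$ with positive probability. Fix such a $\tilde u$.

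There are at most $(2N+1)^m$ possible averages. For each of them, the inequality
\[
|\<X,\varphi(\tilde u/K)\>|\le4L\|\varphi(\tilde u/K)\|\sqrt{m\log N}
\]
fails with probability at most $2N^{-8m}$. So, with probability at least $1-1/N$, it holds for all $K$, $\tilde u$ and both choices of $\varphi$, and also $\|X\|_\infty\le\log N$.

The vectors $\varphi(u/K)$ and $\varphi(\tilde u/K)$ are supported on $\{i:|u_i|>K/2\}$, and differ by at most $\beta$ in each entry. The left side of \eqref{eq:ent} is thus at most
\[
n_K(u)\beta\log N+4L\sqrt{n_K(u)m\log N}\le n_K(u)\log^{-b}N+8L^2m\log^{b+1}N\,.
\]
This proves \eqref{eq:ent}. For \eqref{eq:ent2}, note that $u=r$ if $r\in\ker A$. Sum over dyadic $K'\ge K$, using $\eta(r;K)=\sum_{K'}K'\varphi_0(r/K')$ and $\sum_{K'}K'n_{K'}(r)\le4\|r\|_1$.
\end{proof}

\subsection{Approximate fixed points}

Both theorems rely on the next statement, proved in Section \ref{sec:SE}. The matrices, the scalars and the function $f$ may depend on $N$. The constants $C_1,c_1>0$ and $\kappa<1$ do not.

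\begin{proposition}\label{prop:SE}
Let $\Psi\in\reals^{N\times N}$ be symmetric, $B\in\reals^{N\times n}$, and $a_\Psi,a_B\in[0,C_1]$. Let $\tau$ converge to $\tau_\infty\in(0,\infty)$, and let $H\sim\normal(0,\tau^2)$ and $G\sim\normal(0,1)$ be independent. Assume:
\begin{itemize}
\item[$(i)$] $\|\Psi\|,\|B\|\le C_1$, and $\|\Psi\|_{\max},\ \|\Psi^2-a_\Psi I\|_{\max},\ \|BB^*-a_BI\|_{\max}\le N^{-c_1}$.
\item[$(ii)$] $f:\reals^2\to\reals$ is continuous and $f(-h,-g)=-f(h,g)$. The function $f(h,g)-h$ is bounded by $C_1$, is $C_1$-Lipschitz in $h$, and has total variation at most $C_1$ in $g$ for each $h$.
\item[$(iii)$] $\E\,\partial_1f(H,G)=0$, \ $a_\Psi\E f(H,G)^2+a_B=\tau^2$, \ and \ $a_\Psi\E\{\partial_1f(H,G)^2\}\le\kappa$.
\end{itemize}
Let $\bg=(g,g^0,\tw)\in\reals^N\times\reals^N\times\reals^n$ be standard gaussian. Then there is $h=h(\bg)\in\reals^N$ such that:
\begin{enumerate}
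\item $N^{-1}\E\|h-\Psi f(h,g)-B\tw\|^2$ is negligible.
\item $N^{-1}\sum_i\E(h_i-h_i^{(i)})^2$ is negligible, where the superscript $(i)$ indicates that $g_i$ has been replaced by an independent copy.
\item $N^{-1}\sum_i\E(|h_i|-R)_+^2\le\E(|H|-R)_+^2+N^{-c_1/2}$ for all $R\ge0$.
\item The empirical law of the pairs $(h_i,g_i)$ converges in probability to $\normal(0,\tau_\infty^2)\otimes\normal(0,1)$, weakly and with second moments.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:risk}}\label{sec:proofrisk}

Let $(\gamma,\tau)$ solve \eqref{eq:fp1}, \eqref{eq:fp2} for the measure $\nu_N$, with $Q,p,\theta$ as in \eqref{eq:param}. By Proposition \ref{prop:fp}$(i)$, every subsequence has a further subsequence along which $(\gamma,\tau)$ converges. The limit solves the equations for $\nu$. We will prove \eqref{eq:main} along any such subsequence, with the limiting parameters. Proposition \ref{prop:fp}$(ii)$ is deduced from this fact in Appendix \ref{app:fp}, and the theorem follows.

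We first move part of the noise into the signal. Let $\sigma_0^2=\sigma^2/(2C_0)$ and $\Sigma=\sigma^2I-\sigma_0^2AA^*$. Write $w=\sigma_0Az+\Sigma^{1/2}\tw$, with $z,\tw$ independent and standard gaussian. Then
\begin{equation}\label{eq:split}
y=A\xi+\Sigma^{1/2}\tw\,,\qquad \xi\equiv x_0+\sigma_0z=\Xi(g)\,.
\end{equation}
Here $g$ is standard gaussian, and $\Xi$ is the odd increasing homeomorphism of $\reals$ that maps $\normal(0,1)$ to the law of $X_0+\sigma_0Z$. Define
\begin{equation}\label{eq:choice}
\Psi=I-\frac1pM(M+\gamma I)^{-1},\quad B=\frac1p(M+\gamma I)^{-1}A^*\Sigma^{1/2},\quad f(h,g)=h-\frac{\cl(\Xi(g)+h;\theta)}{1-p}\,.
\end{equation}

We use three lemmas, whose proofs are in Section \ref{sec:aux}. The first one replaces the bounds on singular values used for gaussian matrices.

\begin{lemma}\label{lem:norm}
There is $b$ such that, with probability at least $1-1/N$, every $r$ aligned with $\hv$ satisfies
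\begin{equation}\label{eq:K}
\|r\|\le\big(\|Ar\|+N^{-1/2}\|r\|_1\big)\log^bN\,.
\end{equation}
Under \eqref{eq:R}, this inequality holds for all $r\in\reals^N$.
\end{lemma}

The second one provides an approximate minimizer.

\begin{lemma}\label{lem:sg}
Proposition \ref{prop:SE} applies to \eqref{eq:choice}, with variance $\tau^2-\sigma_0^2$ in place of $\tau^2$. Set $x=\eta(\xi+h;\theta)$ and $v=\cl(\xi+h;\theta)/\theta$. Then the following are negligible:
\[
N^{-1/2}\|A(x-\hx)\|\,,\qquad N^{-1/2}\|v-\hv\|\,,\qquad N^{-1}(\|x\|_1-\|\hx\|_1)_+\,.
\]
\end{lemma}

The third one, a consequence of Lemma \ref{lem:shift}, says that $\hx$ hardly overshoots $x$.

\begin{lemma}\label{lem:over}
Let $\bar x_i$ be the point closest to $\hx_i$ in the interval with endpoints $0$ and $x_i$. Then $N^{-1}\|\hx-\bar x\|_1$ is negligible.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:risk}]
Put $r=\hx-\bar x$ and $u=x-\bar x$. Each $\bar x_i$ lies between $0$ and $x_i$, and also between $0$ and $\hx_i$. Hence $r$ is aligned with $\hv$, and
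\[
\|u\|_1=\|x\|_1-\|\hx\|_1+\|r\|_1\,.
\]
By Lemmas \ref{lem:sg} and \ref{lem:over}, the quantities $\|r\|_1/N$, $\|u\|_1/N$ and $\|A(r-u)\|/\sqrt N$ are negligible.

We claim that $\|\hx-x\|/\sqrt N=\|r-u\|/\sqrt N$ is negligible. Under \eqref{eq:R}, apply \eqref{eq:K} to $r-u$. If instead $X_0$ is bounded, use $|u_i|\le|x_i|\le|\xi_i|+|h_i|$ to get
\[
\|u\|^2\le\|u\|_1\log N+4\sum_i\big(|\xi_i|+|h_i|-\tfrac12\log N\big)_+^2\,.
\]
The $\xi_i$ have gaussian tails. Together with Proposition \ref{prop:SE}(3), this shows that $\|u\|/\sqrt N$ is negligible. So is $\|Ar\|/\sqrt N$, and \eqref{eq:K} applied to $r$ proves the claim.

It remains to find the empirical law of $(x_i,x_{0,i})$. Given $\bg$, the $x_{0,i}$ are independent. The conditional law of $x_{0,i}$ is that of $X_0$ given $X_0+\sigma_0Z=\xi_i$, which is weakly continuous in $\xi_i$. By Chebyshev's inequality and Proposition \ref{prop:SE}(4), the empirical law of $(h_i,\xi_i,x_{0,i})$ converges weakly in probability to the law of $(H,X_0+\sigma_0Z,X_0)$. Here $H$ is independent of $(X_0,Z)$, and gaussian with variance $\lim\tau^2-\sigma_0^2$. Second moments converge as well. Since $x_i=\eta(\xi_i+h_i;\theta)$, we obtain \eqref{eq:main} with $x$ in place of $\hx$. The claim and the Cauchy--Schwarz inequality transfer it to $\hx$.
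\end{proof}

\subsection{Proof of Theorem \ref{thm:DT}}

Let $\delta_N=n/N$. Then $P=\delta_NM$ is the orthogonal projector onto the row space of $A$, and $P^\perp=I-P$ projects onto $\ker A$. Choose $t_0$ with $\prob\{|Z|\ge t_0\}=\eps$. Represent the signs as $s_i=\sign(g_i)1\{|g_i|\ge t_0\}$, with $g$ standard gaussian. Let $S$ be the support of $s$, and set
\[
\Delta(r)=\<s,r\>+\|r_{S^c}\|_1\,.
\]
If $\sign(x_0)=s$, then $\|x_0+r\|_1\ge\|x_0\|_1+\Delta(r)$, with equality for small $r$. So we must determine the sign of $\Delta$ on $\ker A$.

For $\omega\in(0,t_0/2)$, let $\chi$ be the odd function that equals $0$ on $[0,t_0-2\omega]$, equals $1$ on $[t_0-\omega,\infty)$, and is linear in between. For $\vartheta\in(0,1)$ consider the box
\[
\cB(g)=\big\{v\in\reals^N:\ |v_i-\chi(g_i)|\le\vartheta(1-|\chi(g_i)|)\ \text{ for all }i\big\}\subseteq[-1,1]^N\,.
\]
Let $v(g)$ be the minimizer of $\|P^\perp v\|$ over $\cB(g)$ that has least norm, and let $e(g)=P^\perp v(g)$. The next two lemmas are proved in Section \ref{sec:aux}.

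\begin{lemma}\label{lem:cert}
If $\eps<\delta<\delta_c(\eps)$, then with probability tending to one there is $r\in\ker A$ with $\Delta(r)<0$. If $\delta>\delta_c(\eps)$, then $\omega$ and $\vartheta$ can be fixed so that $N^{-1}\E\|e(g)\|^2$ is negligible and $e(g)$ is subgaussian.
\end{lemma}

\begin{lemma}\label{lem:mass}
If $\delta>\delta_c(\eps)$, there is $b_0$ such that, with probability tending to one, $\|r_{S^c}\|_1\ge\|r\|_1\log^{-b_0}N$ for all $r\in\ker A$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:DT}]
$(i)$ Let $\bar v=\E\{v(g)|s\}$ and $\bar e=\E\{e(g)|s\}=P^\perp\bar v$. By the definition of the box, $\bar v_i=s_i$ on $S$ and $|\bar v_i|\le1-c$ on $S^c$. Hence, for $r\in\ker A$,
\begin{equation}\label{eq:Dlow}
\Delta(r)\ge\<\bar v,r\>+c\|r_{S^c}\|_1=\<\bar e,r\>+c\|r_{S^c}\|_1\,.
\end{equation}
By Jensen's inequality, $\bar e$ is subgaussian and $\|\bar e\|/\sqrt N$ is negligible. Normalize $\|r\|_1=N$, and note that
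\[
|\<\bar e,r\>|\le|\<\bar e,\eta(r;K)\>|+K\sqrt N\|\bar e\|\,.
\]
Apply \eqref{eq:ent2} with $b=b_0+1$ and $K$ of order $\log^{b+b'}N$. With probability tending to one, the right side is $O(N\log^{-b_0-1}N)$ uniformly in $r$. Now \eqref{eq:Dlow} and Lemma \ref{lem:mass} give $\Delta(r)>0$.

$(ii)$ For $\eps<\delta$ this is Lemma \ref{lem:cert}. Suppose $\eps\ge\delta$. Since $\delta_c$ is continuous and $\delta_c(\delta)>\delta$, there is $\eps'<\delta$ with $\delta<\delta_c(\eps')$. Delete entries of $s$ independently to reach density $\eps'$. This can only increase $\Delta$, so the lemma applies again.
\end{proof}

\section{State evolution estimates}\label{sec:SE}

In this section we prove Proposition \ref{prop:SE}. For a random $N\times N$ matrix $X$, define
\[
\tn{X}^2=\frac1N\sum_{i=1}^N\E\max_jX_{ij}^2\ \le\ \frac1N\E\|X\|_F^2\,.
\]
For a standard gaussian vector $\bg$ with independent copy $\bar\bg$, we write $\bg_\rho=\rho\,\bg+\sqrt{1-\rho^2}\,\bar\bg$.

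\subsection{Alternating products}

\begin{lemma}\label{lem:words}
Let $L\ge1$. Let $\Psi_0,\dots,\Psi_m$ be deterministic $N\times N$ matrices with $\|\Psi_k\|\le L$ and $\|\Psi_k\|_{\max}\le\mu$. Let $D_k=\diag(d_k(\bg))$, where the maps $d_k$ are smooth and $L$-Lipschitz into $\reals^N$, with $\|d_k\|_\infty\le L$ and $\E d_k=0$. Then, for a universal constant $C$,
\[
\tn{\Psi_0D_1\Psi_1\cdots D_m\Psi_m}\le\mu\,(CmL^{2m}\log N)^m\,.
\]
\end{lemma}
\begin{proof}
Let $\alpha_m$ be the supremum of the left side over all such products with at most $m$ diagonal factors, so that $\alpha_0\le\mu$. Write $W_{k,l}=\Psi_kD_{k+1}\cdots D_l\Psi_l$ and $W=W_{0,m}$. The derivative of $W$ in the direction $\bar\bg$ is
\[
\sum_{k=1}^mW_{0,k-1}\diag(\nabla d_k\,\bar\bg)\,W_{k,m}\,,
\]
where $\nabla d_k$ is the Jacobian. Given $\bg$, each entry in its $i$-th row is a centered gaussian, with standard deviation at most $L^{2m}\sum_k\max_l|(W_{0,k-1})_{il}|$. By \eqref{eq:pisier} and the usual bound on a maximum of $N$ gaussians,
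\[
\tn{W-\E W}\le CmL^{2m}\sqrt{\log N}\,\alpha_{m-1}\,.
\]
Next, $\E W=\Psi_0\,\E\{D_1W_{1,m}\}$. Since $D_1$ is centered, \eqref{eq:cov} applied to each entry gives
\[
\E\{D_1W_{1,m}\}=\sum_{k=2}^m\int_0^1\E\big\{(W_{1,k-1}\circ\Gamma_{k,\rho})W_{k,m}\big\}\,\de\rho\,,\qquad \Gamma_{k,\rho}=\nabla d_1(\bg_\rho)\nabla d_k(\bg)^*\,,
\]
where $\circ$ is the entrywise product. The rows of $\Gamma_{k,\rho}$ have norm at most $L^2$. Therefore
\[
\|W_{1,k-1}\circ\Gamma_{k,\rho}\|_F^2\le L^4\sum_i\max_l(W_{1,k-1})_{il}^2\,,
\]
and $\tn{\E W}\le N^{-1/2}\|\E W\|_F\le mL^{2m}\alpha_{m-1}$. The lemma follows by induction.
\end{proof}

\subsection{The iteration}

Set $T=\lceil(\log\log N)^2\rceil$ and $\omega=e^{-T}$. We smooth $f$ by letting
\[
\tilde f(h,g)=\E f\big(\sqrt{1-\omega^2}\,h+\omega H,\ \sqrt{1-\omega^2}\,g+\omega G\big)\,,\qquad F=\Big(\frac{\E f(H,G)^2}{\E\tilde f(H,G)^2}\Big)^{1/2}\tilde f\,.
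\]
A fixed point lies between two standard gaussians of correlation $\sqrt{1-\omega^2}$ with probability at most $C\omega$. Hence assumption $(ii)$ gives $\E(\tilde f-f)(h,G)^2\le C\omega(1+h^2)$ for every $h$. Also $\E f(H,G)^2\ge\E(|H|-C_1)_+^2\ge c$. So the normalizing factor is $1+O(\sqrt\omega)$, and
\begin{equation}\label{eq:smooth}
\E\{[F(h,G)-f(h,G)]^2\}\le C\omega(1+h^2)\quad\text{for every }h\in\reals\,.
\end{equation}
The function $F$ is odd and smooth. Call its partial derivatives $F_1,F_2$. Then $|F_1|\le C$, and all derivatives of orders $1$ to $3$ are bounded by $e^{CT}$. Smoothing preserves means and contracts $L^2$ under the law of $(H,G)$. So, for some fixed $\kappa'<1$,
\begin{equation}\label{eq:F}
\E F_1(H,G)=0\,,\qquad a_\Psi\E F(H,G)^2+a_B=\tau^2\,,\qquad a_\Psi\E F_1(H,G)^2\le\kappa'\,.
\end{equation}

The iteration is
\begin{equation}\label{eq:amp}
h^0=\tau g^0\,,\qquad h^{t+1}=\Psi F(h^t,g)+B\tw\,,\qquad 0\le t\le T\,.
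\end{equation}
Each $h^t$ is an odd function of $\bg$, hence centered, and is $e^{CT}$-Lipschitz. Let $\Pi_g,\Pi_0,\Pi_w$ be the coordinate projections of $\bg$ onto $g,g^0,\tw$. Put $D_t=\diag F_1(h^t,g)$ and $E_t=\diag F_2(h^t,g)$. The Jacobian of $h^t$ is
\begin{equation}\label{eq:jac}
J_t=\sum_{j=0}^tU_{t,j}R_j\,,\qquad U_{t,j}=\Psi D_{t-1}\Psi D_{t-2}\cdots\Psi D_j\,,
\end{equation}
where $U_{t,t}=I$, $R_0=\tau\Pi_0$, and $R_j=\Psi E_{j-1}\Pi_g+B\Pi_w$ for $j\ge1$.

\subsection{State evolution}

We follow two correlated runs of \eqref{eq:amp}. Fix $\rho\in[0,1]$. A prime on a function of $\bg$ will denote its value at $\bg_\rho$.

Define covariances $q_{s,t}(\rho)$ by $q_{0,0}=\tau^2\rho$, by $q_{0,t}=q_{t,0}=0$ for $t\ge1$, and by
\begin{equation}\label{eq:q}
q_{s+1,t+1}(\rho)=a_\Psi\E_{s,t}\{F(H,G)F(H',G')\}+a_B\rho\,.
\end{equation}
Under $\E_{s,t}$, the pair $(H,H')$ is centered gaussian with variances $\tau^2$ and covariance $q_{s,t}(\rho)$. It is independent of $(G,G')$, a pair of standard gaussians with correlation $\rho$. By induction and \eqref{eq:F}, we have $|q_{s,t}|\le\tau^2$, $q_{t,t}(1)=\tau^2$ and $q_{s,t}(0)=0$.

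Let $k_{s,t}=\de q_{s,t}/\de\rho$. Gaussian integration by parts in \eqref{eq:q} yields
\begin{equation}\label{eq:k}
k_{s+1,t+1}=\ell_{s,t}\,k_{s,t}+r_{s+1,t+1}\,,
\end{equation}
where
\[
\ell_{s,t}=a_\Psi\E_{s,t}\{F_1(H,G)F_1(H',G')\}\,,\qquad r_{s+1,t+1}=a_\Psi\E_{s,t}\{F_2(H,G)F_2(H',G')\}+a_B\,.
\]
We set $r_{s,t}=k_{s,t}$ if $\min(s,t)=0$. The error to be controlled is
\[
\epsilon_m=\sup_{\rho\in[0,1]}\ \max_{s,t\le m}\ \Big\{\tn{J_s(J_t')^*-k_{s,t}(\rho)I}+\tn{J_s\Pi_g^*}\Big\}\,.
\]

\begin{lemma}\label{lem:clt}
Let $s,t\le m\le T+1$, and let $\varphi:\reals^4\to\reals$ have a $1$-Lipschitz gradient. Then
\[
\frac1N\sum_{i=1}^N\Big(\E\varphi\big(h^s_i,g_i,(h^t_i)',g_i'\big)-\E_{s,t}\varphi(H,G,H',G')\Big)^2\le C\epsilon_m^2\,.
\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:stein} to $(h^s_i,g_i,(h^t_i)',g_i')$, viewed as a function of $(\bg,\bar\bg)$. We list the entries of the matrix $\Gamma$ that appears there.

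The entry pairing $h_i^s$ with $(h_i^t)'$ is $\rho\int_0^1(J_sJ_t^*)_{ii}\,\de u$, where the two Jacobians are evaluated at standard gaussian vectors with correlation $\rho u$. It is to be compared with $q_{s,t}(\rho)=\rho\int_0^1k_{s,t}(\rho u)\,\de u$. The two diagonal entries for $h$ have the same form, with $\rho=1$ and equal time indices. An entry pairing a coordinate of $h$ with one of $g$ is an average of values of $(J_s\Pi_g^*)_{ii}$ or $(J_t\Pi_g^*)_{ii}$, multiplied by $1$ or $\rho$. It is to be compared with $0$. The remaining entries equal the covariances exactly.

By Minkowski's inequality, each discrepancy has root mean square at most $\epsilon_m$, the mean being over $i$ and the randomness.
\end{proof}

\begin{lemma}\label{lem:eps}
We have $\epsilon_{T+1}\le N^{-c_1+o(1)}$.
\end{lemma}
\begin{proof}
Clearly $\epsilon_0=0$. Let $1\le m\le T+1$ and $s,t\le m$. Write $X\simeq Y$ if
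\[
\tn{X-Y}\le e^{CT^3}(N^{-c_1}+\epsilon_{m-1})\,,
\]
with $C$ independent of $m$, $\rho$ and the time indices. We show that $\epsilon_m$ obeys this bound.

The diagonal matrices that occur below are $D_j$, $D_l'$, $D_jD_l'$ and $E_jE_l'$, with $j,l\le m-1$. Their norms and Lipschitz constants are at most $e^{CT}$. If $D$ is one of them, let $\bar D$ be the scalar that $\E_{j,l}$ predicts for the mean of its diagonal entries. Lemma \ref{lem:clt} gives
\begin{equation}\label{eq:center}
N^{-1/2}\|\E D-\bar DI\|_F\le e^{CT}\epsilon_{m-1}\,.
\end{equation}
By \eqref{eq:F}, $\bar D=0$ when $D$ is $D_j$ or $D_l'$.

Consider a product of $O(T)$ factors that alternate between the matrices $\Psi$, $\Psi^2-a_\Psi I$, $BB^*-a_BI$ and matrices of the form $D-\bar DI$. Suppose it starts and ends with a factor of the first kind. By \eqref{eq:center}, replacing each $D-\bar DI$ by $D-\E D$ changes it by at most $e^{CT^2}\epsilon_{m-1}\sqrt N$ in Frobenius norm. Lemma \ref{lem:words} then shows that the product is $\simeq0$. This remains true after multiplication on either side by a diagonal matrix of norm at most $e^{CT}$.

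In particular $J_s\Pi_g^*=\sum_{j\ge1}U_{s,j}\Psi E_{j-1}\simeq0$. Also $U_{s,j}\simeq0$ for $j<s$, and $(U_{t,l}')^*\simeq0$ for $l<t$. Now let $U=U_{s,j}$ and $U'=U'_{t,l}$. From the identity
\[
\Psi D\Psi=a_\Psi\bar D\,I+\bar D(\Psi^2-a_\Psi I)+\Psi(D-\bar DI)\Psi
\]
and the preceding paragraph, we get
\begin{equation}\label{eq:peel}
U\Psi D\Psi(U')^*\simeq a_\Psi\bar D\,U(U')^*\,,\qquad UBB^*(U')^*\simeq a_B\,U(U')^*\,.
\end{equation}
For $j,l\ge1$ we have $R_j(R_l')^*=\Psi E_{j-1}E_{l-1}'\Psi+BB^*$. Otherwise $R_j(R_l')^*=r_{j,l}I$. So \eqref{eq:jac} and \eqref{eq:peel} give
\[
J_s(J_t')^*\simeq\sum_{j\le s,\ l\le t}r_{j,l}\,U_{s,j}(U_{t,l}')^*\,.
\]
If $j<s$ and $l<t$, then \eqref{eq:peel} with $D=D_jD_l'$ gives $U_{s,j}(U_{t,l}')^*\simeq\ell_{j,l}\,U_{s,j+1}(U_{t,l+1}')^*$. We repeat this until one of the two factors is the identity. The result is $\simeq0$ unless both are. Hence
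\[
J_s(J_t')^*\simeq\sum_{j=0}^{\min(s,t)}r_{s-j,t-j}\prod_{l=1}^j\ell_{s-l,t-l}\ I=k_{s,t}I\,,
\]
by \eqref{eq:k}. We have added $O(T^3)$ errors, with coefficients at most $e^{CT}$. Thus $\epsilon_m\le e^{CT^3}(N^{-c_1}+\epsilon_{m-1})$. It follows that $\epsilon_{T+1}\le e^{CT^4}N^{-c_1}$, and $T^4=o(\log N)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:SE}}

Take $h=h^T$. The Poincar\'e inequality in the variable $g_i$ gives $\E(h_i-h_i^{(i)})^2\le2\E(J_T\Pi_g^*)_{ii}^2$. So (2) follows from Lemma \ref{lem:eps}.

Statement (3) follows from Lemmas \ref{lem:clt} and \ref{lem:eps}, because $(|h|-R)_+^2$ has a $2$-Lipschitz derivative. The same lemmas give the convergence of $\E\|h\|^2/N$, and of $\E N^{-1}\sum_i\varphi(h_i,g_i)$ for smooth compactly supported $\varphi$. These empirical averages, and $\|h\|/\sqrt N$, are $N^{-1/2+o(1)}$-Lipschitz in $\bg$. Their variances therefore vanish, which proves (4).

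For (1), let $d_t=\tau^2-q_{t,t+1}(1)$. The derivative of $\E\{F(H,G)F(H',G)\}$ with respect to the covariance of $(H,H')$ is $\E\{F_1(H,G)F_1(H',G)\}\le\E F_1(H,G)^2$. By \eqref{eq:F} and \eqref{eq:q}, this implies $d_{t+1}\le\kappa'd_t$. Lemma \ref{lem:clt} with $\rho=1$ now gives
\[
N^{-1}\E\|h^{T+1}-h^T\|^2\le2\tau^2(\kappa')^T+C\epsilon_{T+1}\,,
\]
which is negligible.

It remains to replace $F$ by $f$. The function $F-f$ is $C$-Lipschitz in its first argument, and $h_i^{(i)}$ is independent of $g_i$. By \eqref{eq:smooth},
\[
\E\{(F-f)(h_i,g_i)^2\}\le C\,\E(h_i-h_i^{(i)})^2+C\omega(1+\E h_i^2)\,.
\]
The average of the right side over $i$ is negligible, by (2) and (3). \qed

\section{Proofs of auxiliary lemmas}\label{sec:aux}

\subsection{Proof of Lemma \ref{lem:norm}}

Assume first \eqref{eq:R}. Let $r'$ retain the $k=\lfloor N/\log^{C_0}N\rfloor$ largest entries of $r$. Then $\|r-r'\|\le\|r\|_1/\sqrt k$ and $\|r'\|\le2\|Ar\|+2\|A\|\,\|r-r'\|$. This gives \eqref{eq:K}.

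Assume now $|X_0|\le R$. We check that $\Xi$ is Lipschitz, rescaling so that $\sigma_0=1$. Let $\phi$ and $\bar\Phi$ be the standard gaussian density and upper tail, and let $\varrho$ be the density of $X_0+Z$. Then $|\Xi(t)-t|\le R$ and $\Xi'(t)=\phi(t)/\varrho(\Xi(t))$. For $t>2R$, the standard bounds on Mills' ratio give
\[
\frac{\phi(t)}{1+t}\le\bar\Phi(t)=\E\bar\Phi(\Xi(t)-X_0)\le\frac{\varrho(\Xi(t))}{t-2R}\,.
\]
So the even continuous function $\Xi'$ is bounded. By \eqref{eq:split}, $\hv$ is an odd $C$-Lipschitz function of $(g,\tw)$, and hence subgaussian.

We work on the event of Lemma \ref{lem:entropy}, with $X=\hv$ and $b=1$. By homogeneity, it suffices to bound $\|r\|/\sqrt N$ by a power of $\log N$ when $r$ is aligned with $\hv$, $\|r\|_1\le N$ and $\|Mr\|\le\sqrt N$. Put $u=r-Mr$.

For dyadic $K$, at most $N/K^2$ indices have $|(Mr)_i|>K$. At any other index with $|u_i|>K$, the entry $r_i$ is non-zero and has the sign of $u_i$, so that $\hv_i=\sign(u_i)$. Therefore $\<\hv,\varphi_0(u/K)\>\ge n_{4K}(u)-2N/K^2$, and \eqref{eq:ent} gives
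\[
n_{4K}(u)\le\frac{n_K(u)}{\log N}+\frac{3N\log^{b'}N}{K^2}\,.
\]
Let $W=\max_KK^2n_K(u)$, which is finite. The values $K=1,2$ contribute at most $4N$. Hence $W\le16W/\log N+48N\log^{b'}N$, and so $W\le96N\log^{b'}N$. As $\|u\|_\infty\le N$, only $O(\log N)$ values of $K$ matter, and
\[
\|u\|^2\le N+\sum_KK^2n_K(u)\le CN\log^{b'+1}N\,.
\]
Finally $\|r\|\le\|u\|+\sqrt N$. \qed

\subsection{Proof of Lemma \ref{lem:sg}}

By Proposition \ref{prop:fp}$(i)$, the numbers $\gamma,\tau,\theta,p,1-p$ are bounded away from $0$ and $\infty$. Equation \eqref{eq:fp2} gives $\tau^2\ge\sigma^2/C_0=2\sigma_0^2$. Set $\tau_1^2=\tau^2-\sigma_0^2$.

The matrices $\Psi$, $\Psi^2$ and $BB^*=p^{-2}(M+\gamma I)^{-2}(\sigma^2M-\sigma_0^2M^2)$ are polynomials of degree at most two in $(M+\gamma I)^{-1}$, with bounded coefficients. So Definition \ref{def:inc}$(b)$ gives assumption $(i)$ of Proposition \ref{prop:SE}, with
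\[
a_\Psi=\frac{\Var(Q)}{p^2}\,,\qquad a_B=\frac1{p^2}\Big(\sigma^2\,\E\frac{\Lambda}{(\Lambda+\gamma)^2}-\sigma_0^2\,\E Q^2\Big)\ge0\,.
\]
Assumption $(ii)$ holds because $\Xi$ is odd and increasing.

For $(iii)$, let $H\sim\normal(0,\tau_1^2)$, so that $\Xi(G)+H$ has the law of $X_0+\tau Z$. By \eqref{eq:fp1}, $\E\partial_1f=0$ and $\E(\partial_1f)^2=p/(1-p)$. Hence
\[
1-a_\Psi\E(\partial_1f)^2=\frac{\E\{Q(1-Q)\}}{p(1-p)}\ge\frac{\gamma}{C_0+\gamma}\,.
\]
Integration by parts gives $\E f^2=(1-p)^{-2}\E\cl(X_0+\tau Z;\theta)^2-\tau_1^2$. With this, the identity $a_\Psi\E f^2+a_B=\tau_1^2$ is a rearrangement of \eqref{eq:fp2}. So the proposition applies.

We have $v\in\partial\|x\|_1$ and $x=\xi+h-\theta v$. Substituting \eqref{eq:choice}, \eqref{eq:split} and \eqref{eq:param}, we find
\[
d\equiv p(M+\gamma I)\big(h-\Psi f(h,g)-B\tw\big)=\lambda v-A^*(y-Ax)\,.
\]
Thus $d$ is a subgradient of $\cost$ at $x$, and $\|d\|/\sqrt N$ is negligible.

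We also need a priori bounds. Both $\E\|x\|^2/N$ and $\E\|y\|^2/N$ are bounded. The vector $\hx$ is aligned with $\hv$, and $\cost(\hx)\le\cost(0)=\|y\|^2/2$. So, on the event of Lemma \ref{lem:norm},
\begin{equation}\label{eq:apriori}
N^{-1/2}\|\hx\|\le C(1+\|y\|^2/N)\log^bN\,.
\end{equation}
Now $d=\lambda(v-\hv)+M(x-\hx)$, and $\<v-\hv,x-\hx\>\ge0$ by convexity. Hence $\|A(x-\hx)\|^2\le\|d\|\,\|x-\hx\|$, which proves the first claim. The second follows from the same expression for $d$. The third follows from
\[
\lambda(\|x\|_1-\|\hx\|_1)\le\lambda\<v,x-\hx\>=\<d,x-\hx\>+\<y-Ax,A(x-\hx)\>\,.
\]
\qed

\subsection{Proof of Lemma \ref{lem:over}}

Replacing $g_i$ by an independent copy changes $\xi_i$ to an independent copy $\xi_i'$. It changes $\hv_i$ to $\hv_i^{(i)}=\hv_i(y+(\xi_i'-\xi_i)Ae_i)$. Define
\[
\zeta_i=\E\Big\{\big|\hv_i^{(i)}-\theta^{-1}\cl(\xi_i'+h_i;\theta)\big|\ \Big|\ \bg\Big\}\,.
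\]
The resampled instance has the same law as the original one, and so
\[
\E\zeta_i\le\E|\hv_i-v_i|+\theta^{-1}\E|h_i-h_i^{(i)}|\,.
\]
Recall that $|\hv_i-v_i|\le2$. By Lemma \ref{lem:sg} and Proposition \ref{prop:SE}(2), there is a negligible sequence $\beta=\beta_N>0$ with $N^{-1}\sum_i\E\zeta_i\le\beta^4$.

The density of $\xi_i'$ at $t$ is at least $ce^{-Ct^2}$. We may therefore choose $R=c'\sqrt{\log(1/\beta)}$, with $c'>0$ fixed, so that this density is at least $\beta$ on $[-R-\theta,R+\theta]$.

Suppose that $|h_i|\le R$ and $\hx_i>\max(x_i,0)+2\beta$. Then $\hx_i>0$ and $\xi_i-\hx_i<\theta-h_i-2\beta$. Given $\bg$, the event
\[
\theta-2\beta\le\xi_i'+h_i\le\theta-\beta
\]
has probability at least $\beta^2$. On this event $\xi_i'-\xi_i\ge-\hx_i$, so Lemma \ref{lem:shift} gives $\hv_i^{(i)}=1$. But on the same event $\theta^{-1}\cl(\xi_i'+h_i;\theta)\le1-\beta/\theta$. Hence $\zeta_i\ge\beta^3/\theta$. The case $\hx_i<\min(x_i,0)-2\beta$ is symmetric.

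We conclude that $|\hx_i-\bar x_i|\le2\beta$ outside the set
\[
J=\{i:\ |h_i|>R\ \text{ or }\ \zeta_i\ge\beta^3/\theta\}\,.
\]
By Markov's inequality and Proposition \ref{prop:SE}(3), $\E|J|/N\le\theta\beta+Ce^{-cR^2}+N^{-c}$, which is negligible. Since $|\hx_i-\bar x_i|\le|\hx_i|$ for all $i$, we have $\|\hx-\bar x\|_1\le2\beta N+|J|^{1/2}\|\hx\|$. The lemma follows from \eqref{eq:apriori}. \qed

\subsection{Proof of Lemma \ref{lem:cert}}

In both cases $\eps<\delta$. We begin with a scalar computation. Let $m(a)=\E|\eta(Z;a)|$. Integration by parts gives
\begin{equation}\label{eq:clip}
\E\cl(Z;a)^2=\prob\{|Z|\le a\}-a\,m(a)\,,\qquad \E\,\eta(Z;a)^2=\prob\{|Z|>a\}-a\,m(a)\,.
\end{equation}
The function minimized in \eqref{eq:dc} has derivative $2\eps a-2(1-\eps)m(a)$, which is strictly increasing. Let $a_*$ be its zero. By \eqref{eq:clip}, $1-\delta_c(\eps)=(1-\eps)\prob\{|Z|\le a_*\}$. Define $a_0,\alpha_0>0$ by
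\[
(1-\eps)\prob\{|Z|\le a_0\}=1-\delta\,,\qquad \eps\alpha_0^2=(1-\eps)a_0\,m(a_0)\,.
\]
If $\delta>\delta_c(\eps)$, then $a_0<a_*$ and so $\alpha_0>a_0$. If $\delta<\delta_c(\eps)$, both inequalities are reversed.

Next consider
\[
u(h,g)=\alpha\chi(g)+\beta(1-|\chi(g)|)\cl(h;a)\,,\qquad f(h,g)=h-\frac{u(h,g)}{1-\delta_N}\,.
\]
With $Z,G$ independent standard gaussians, determine $\beta$ and then $\alpha>0$ by
\begin{equation}\label{eq:ucond}
\E\,\partial_1u(Z,G)=1-\delta_N\,,\qquad \E\,u(Z,G)^2=1-\delta_N\,.
\end{equation}
As $(a,\omega,\delta_N)\to(a_0,0,\delta)$, we have $(\alpha,\beta)\to(\alpha_0,1)$, by \eqref{eq:clip}. Fix $a$ slightly larger than $a_0$, and then $\omega$ small. For $N$ large, $\beta$ is then bounded by a constant less than $1$, and $(a,\alpha,\beta)$ is as close as we wish to $(a_0,\alpha_0,1)$.

We apply Proposition \ref{prop:SE} with $\Psi=I-M$, $B=0$, $\tau=1$, $a_B=0$ and $a_\Psi=1/\delta_N-1$. Assumption $(i)$ holds since $\Psi^2-a_\Psi I=(1/\delta_N-2)(M-I)$, and $(ii)$ is clear. From \eqref{eq:ucond} we get $\E\partial_1f=0$ and $\E f^2=\delta_N/(1-\delta_N)$. Since $0\le\partial_1u\le\beta$, we also get $a_\Psi\E(\partial_1f)^2\le1-(1-\beta)/\delta_N$. This is $(iii)$.

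Write $u$ for the vector $u(h,g)$. Using $M=P/\delta_N$, we find
\[
h-\Psi f(h,g)=\frac{P^\perp u}{1-\delta_N}+\frac{P(h-u)}{\delta_N}\,.
\]
Therefore $N^{-1}\E\|P^\perp u\|^2$ and $N^{-1}\E\|P(h-u)\|^2$ are both negligible.

\emph{The case $\delta<\delta_c(\eps)$.} Take $r=P^\perp(h-u)$. Since $\Delta$ is $\sqrt N$-Lipschitz, $\Delta(r)/N$ and $\Delta(h-u)/N$ have the same limit in probability. It is given by Proposition \ref{prop:SE}(4), because the test function grows linearly and is continuous off a null set. As $(a,\omega)\to(a_0,0)$, this limit tends to
\[
-\eps\alpha_0+(1-\eps)m(a_0)=\eps\alpha_0(\alpha_0/a_0-1)<0\,.
\]
So it is negative for a suitable choice of $a$ and $\omega$.

\emph{The case $\delta>\delta_c(\eps)$.} We can arrange that $\beta a/\alpha\le\vartheta$ for a fixed $\vartheta<1$. Then $u/\alpha\in\cB(g)$, and so $\|e(g)\|\le\|P^\perp u\|/\alpha$. This proves the bound on $\E\|e(g)\|^2$.

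The vector $e(g)$ is the unique point of least norm in $P^\perp\cB(g)$, so it is odd in $g$. It remains to show that it is Lipschitz. Write $\cB(g)=\prod_i[b_i^-,b_i^+]$, and use primes for a second point $g'$. The endpoints are $(2/\omega)$-Lipschitz in $g_i$. By optimality, $v_i=b_i^-$ if $e_i>0$, and $v_i=b_i^+$ if $e_i<0$. (Here $e_i$ is the $i$-th entry of $e(g)$.)

If $e_i>e_i'$, then $e_i>0$ or $e_i'<0$. In the first case $v_i-v_i'\le b_i^--(b_i^-)'$, and in the second $v_i-v_i'\le b_i^+-(b_i^+)'$. The situation $e_i<e_i'$ is symmetric. Consequently
\[
\|e-e'\|^2=\<e-e',v-v'\>\le\frac2\omega\sum_i|e_i-e_i'|\,|g_i-g_i'|\,,
\]
and $e$ is $(2/\omega)$-Lipschitz. \qed

\subsection{Proof of Lemma \ref{lem:mass}}

Apply Lemma \ref{lem:entropy} with $b=1$ and $X_i=1\{i\notin S\}-(1-\eps)$. Let $K$ be the smallest dyadic number above $\log^{b'+1}N$, and let $L=K^4$. Choose $b_0$ with $L^3=o(\log^{b_0}N)$. Call $r\in\ker A$ \emph{bad} if $\|r\|_1=N$ and $\|r_{S^c}\|_1<N\log^{-b_0}N$. All estimates below are uniform over bad vectors, on events whose probability tends to one.

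Let $S^+=\{i:|g_i|\ge t_0-\omega\}\supseteq S$. Given $S^+$, its elements fall outside $S$ independently, with some probability $q>0$. We will show that all bad vectors are close to a small set determined by $S^+$. The random subset $S^+\setminus S$ must then capture part of their mass.

\emph{Large entries.} For bad $r$, inequality \eqref{eq:ent2} gives $(1-\eps)\|\eta(r;K)\|_1\le\|r_{S^c}\|_1+o(N)=o(N)$. Hence
\begin{equation}\label{eq:flat}
\sum_{i\in S^+}\min(|r_i|,K)=N-o(N)\,.
\end{equation}

\emph{Small eigenvalues.} For $J\subseteq[N]$, consider the principal submatrix of $M$ indexed by $S^+\cup J$. Let $V_J\subseteq\reals^N$ be the span of its eigenvectors with eigenvalue at most $L^{-2}$. On $S^+$ we have $v(g)=\sign(g)$. So each unit vector $u\in V_\emptyset$ satisfies
\[
|\<u,\sign(g)\>|=|\<Pu,v(g)\>+\<u,e(g)\>|\le\sqrt N/L+\|e(g)\|\,.
\]
Given $S^+$, the signs are independent and uniform. The projection of $\sign(g)$ onto $V_\emptyset$ thus has conditional mean square norm $\dim V_\emptyset$. By Lemma \ref{lem:cert}, $\E\dim V_\emptyset\le3N/L^2$. We may therefore assume $\dim V_\emptyset\le N/L$. By interlacing, $\dim V_J\le2N/L$ whenever $|J|\le N/L$.

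Take a $1$-net of the ball of radius $N$ in each of these spaces. The union ${\cal N}$ of the nets depends only on $S^+$, and $\log|{\cal N}|\le C(N/L)\log N$.

\emph{Approximation.} For bad $r$, let $J=\{i:|r_i|>L\}$, so that $|J|\le N/L$. Let $r'$ be the restriction of $r$ to $S^+\cup J$. Then $\|r-r'\|^2\le L\|r_{S^c}\|_1$. The distance from $r'$ to $V_J$ is at most $L\|Ar'\|\le CL\|r-r'\|$. By the choice of $b_0$, there is $u\in{\cal N}$ with $\|r-u\|=o(\sqrt N)$, and hence $\|r-u\|_1=o(N)$.

\emph{Conclusion.} Given $S^+$, Hoeffding's inequality shows that, for each $u\in{\cal N}$,
\[
\sum_{i\in S^+\setminus S}\min(|u_i|,K)\ge q\sum_{i\in S^+}\min(|u_i|,K)-\frac{qN}2
\]
except with probability $\exp(-q^2N/(2K^2))$. Since $L=K^4$ and $K\ge\log N$, we can take a union bound over ${\cal N}$. With \eqref{eq:flat}, this gives $\|r_{S^c}\|_1\ge qN/2-o(N)$ for every bad $r$. So there are no bad vectors. \qed

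\appendix

\section{Proof of Proposition \ref{prop:fp}}\label{app:fp}

$(i)$ Fix $\gamma$ and divide \eqref{eq:fp2} by $\tau^2$. The quantity $\E\min\{(X_0/\tau+Z)^2,\theta^2/\tau^2\}$ is non-increasing in $\tau$, because $|x+Z|$ is stochastically increasing in $|x|$. So the right side decreases strictly from $\infty$ to $0$. There is thus a unique root $\tau(\gamma)$, and it is continuous in $\gamma$.

Uniformly in $\nu$, we have
\[
\frac1{2(C_0+\gamma)}\le p\le\frac{C_0}{C_0+\gamma}\,,\qquad \theta\le\frac{2\lambda(C_0+\gamma)}{\gamma}\,,\qquad \tau(\gamma)^2\ge\frac{\sigma^2}{C_0}\,.
\]
Since $\cl^2\le\theta^2$, the root $\tau(\gamma)$ is also bounded above on compact sets of $\gamma$. Let $\pi(\gamma)$ be the right side of \eqref{eq:fp1} at $\tau=\tau(\gamma)$. It suffices to show, uniformly in $\nu$, that $\pi>p$ for large $\gamma$ and $\pi<p$ for small $\gamma$.

For $\gamma\ge1$ we have $\pi\ge\prob\{\tau|Z|>\theta\}\ge c$, while $p\to0$ as $\gamma\to\infty$. This gives the first assertion.

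Suppose the second fails. Then $\pi\ge p\ge c$ along a sequence with $\gamma\to0$, where $\nu$ may vary. Since $\tau\ge c$, the ratio $a=\theta/\tau$ stays bounded. The density of $X_0/\tau+Z$ is bounded below on bounded sets, so
\[
1-p\ge1-\pi\ge ca\ge\frac{c\lambda(1-p)}{\gamma\tau}\,.
\]
Hence $\tau\ge c/\gamma\to\infty$. As $0\le Q\le1$, we have $\Var(Q)\le(1-p)\E Q^2$. Also $\Lambda/(\Lambda+\gamma)^2\le1/(4\gamma)$. So \eqref{eq:fp2} yields
\[
1\le\frac{\E\cl(X_0/\tau+Z;a)^2}{1-\pi}+\frac{\sigma^2}{4\gamma p^2\tau^2}\,.
\]
The last term tends to $0$. Pass to a subsequence with $a\to a_\infty$. If $a_\infty=0$, the first term is at most $a/c\to0$. Otherwise it tends to $\E\cl(Z;a_\infty)^2/\prob\{|Z|\le a_\infty\}$, which is less than $1$ by \eqref{eq:clip}. Both cases are contradictory.

$(ii)$ As in \cite{BM12}, we deduce uniqueness from the limit theorem. The third example of Section \ref{sec:ex} provides a deterministic incoherent sequence that satisfies \eqref{eq:R} and has $\nu_N=\nu$. For this sequence, the argument of Section \ref{sec:proofrisk} can be run with any solution $(\gamma,\tau)$, and it does not use uniqueness. So the law of $\eta(X_0+\tau Z;\theta)$ is the same for all solutions. Its mass at $0$ is $1-p$, which is strictly increasing in $\gamma$. Hence $\gamma$ is unique, and so is $\tau=\tau(\gamma)$. \qed

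\section{Useful reference material}\label{app:ref}

Let $\bg,\bar\bg$ be independent standard gaussian vectors, and let $\bg_\rho=\rho\,\bg+\sqrt{1-\rho^2}\,\bar\bg$.

A real $L$-Lipschitz function $u$ satisfies $\E e^{u(\bg)-\E u(\bg)}\le e^{L^2/2}$, and the Poincar\'e inequality $\Var u(\bg)\le\E\|\nabla u(\bg)\|^2$.

For a smooth Lipschitz map $Y$ into a finite-dimensional space, and a convex function $\Phi\ge0$, the Maurey--Pisier inequality \cite{Pis86} states that
\begin{equation}\label{eq:pisier}
\E\,\Phi\big(Y(\bg)-\E Y(\bg)\big)\le\E\,\Phi\Big(\frac\pi2\,\nabla Y(\bg)\,\bar\bg\Big)\,.
\end{equation}

For smooth real Lipschitz functions $u,v$, one has the covariance identity \cite{Cha09,NP12}
\begin{equation}\label{eq:cov}
{\rm Cov}\big(u(\bg),v(\bg)\big)=\int_0^1\E\<\nabla u(\bg_\rho),\nabla v(\bg)\>\,\de\rho\,.
\end{equation}

Finally, let $Y(\bg)\in\reals^d$ be centered, smooth and Lipschitz. Let $Y_*\sim\normal(0,\Sigma_*)$, with $\Sigma_*$ possibly singular, and put $\Gamma_{ab}=\int_0^1\<\nabla Y_a(\bg_u),\nabla Y_b(\bg)\>\,\de u$. If $\varphi$ has a $1$-Lipschitz gradient, then \cite[Section 6.1]{NP12}
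\begin{equation}\label{eq:stein}
|\E\varphi(Y)-\E\varphi(Y_*)|\le\frac12\sum_{a,b}\E|\Gamma_{ab}-(\Sigma_*)_{ab}|\,.
\end{equation}
For smooth $\varphi$, this is obtained by differentiating $\E\varphi(\sqrt t\,Y+\sqrt{1-t}\,Y_*)$ in $t$ and using \eqref{eq:cov}. The general case follows by mollification.

\end{document}
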